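\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Normal modes of multiclass TASEP]{Scaling limit of the normal modes of TASEP\\ with class-dependent rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that in a one-dimensional system with several conservation laws, normal modes with distinct speeds and nonzero self-coupling decouple on large scales, and that each has Kardar--Parisi--Zhang (KPZ) fluctuations. We prove this prediction for the totally asymmetric simple exclusion process with any number $n$ of classes, in which class $i$ overtakes class $j>i$ at rate $a_i-b_j$. For three classes all positive rates have this form, so the totally asymmetric Arndt--Heinzel--Rittenberg model is included. Around every positive density vector, the $n-1$ normal modes converge jointly to KPZ fixed points driven by independent directed landscapes. The limiting initial profiles may be general upper semicontinuous functions, and no knowledge of the invariant measures is needed. When the rates are differences of speeds, we deduce that the equilibrium correlation matrix of the modes becomes diagonal, with the Pr\"ahofer--Spohn function on the diagonal. The proof replaces monotone coupling by martingales built from the interchangeability of exponential queues.
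\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{KPZ universality with several conservation laws}
A driven one-dimensional system with one conserved quantity is expected, generically, to belong to the Kardar--Parisi--Zhang (KPZ) class. Viewed along a characteristic and rescaled with exponents $1\!:\!2\!:\!3$, its height function should converge to the KPZ fixed point \cite{MQR}, a Markov process whose driving noise is the directed landscape (DL) \cite{DOV}.

Fluids, mixtures and anharmonic chains conserve several quantities. Their fluctuations are described by \emph{nonlinear fluctuating hydrodynamics}, a physical theory due to van Beijeren \cite{vB} and Spohn \cite{Spohn}. Diagonalizing the linearized conservation laws produces \emph{normal modes}, each with a speed of its own. The modes remain coupled at second order. The \emph{decoupling hypothesis} asserts that if the speeds differ and the self-couplings do not vanish, then the cross-couplings disappear in the scaling limit, and each mode behaves like a KPZ system with one component.

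\subsection{Multiclass exclusion processes}
In the usual multiclass totally asymmetric simple exclusion process (TASEP), a particle of class $i$ overtakes a right neighbor of class $j>i$ at rate one. Ferrari and Martin \cite{FM} built its stationary distributions from queues, and Amir, Angel and Valk\'o \cite{AAV} coupled them in the speed process. Busani, Sepp\"al\"ainen and Sorensen \cite{BSS} proved that the speed process scales to the stationary horizon, which describes the regime where the speeds of the modes nearly coincide. This model has a special feature. Merging the classes $1,\dots,k$, and merging the others, gives an ordinary TASEP. Hence each normal mode is a Markov process by itself.

This feature is lost once the rate of overtaking depends on the two classes. The best known example is the model of Arndt, Heinzel and Rittenberg (AHR) \cite{AHR}, which Ferrari, Sasamoto and Spohn \cite{FSS} used to test the decoupling hypothesis numerically. Versions with many classes were introduced by Karimipour \cite{Kar}, Lam and Williams \cite{LW}, and Cantini \cite{Can16}. For three classes, the currents were computed by Bethe ansatz in \cite{Can08} and the conservation laws were analyzed in \cite{CZ}. See \cite{SZ} for the conservation laws of exchange processes with more species.

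\subsection{Earlier work on decoupling}
Three kinds of rigorous results are available. When the asymmetry vanishes with the scaling parameter, multispecies systems converge to stochastic Burgers equations \cite{BFS,CGMO}. When the rates do not depend on the classes, decoupling statements for the autonomous modes are proved in \cite{ACH,FG}. For interacting modes at fixed asymmetry, the closest result is that of Chen, de Gier, Hiki, Sasamoto and Usui \cite{CGHSU}. They treat an AHR model with product invariant measures, started from a step--Bernoulli configuration with finitely many particles. Through an exact formula they show that the probability that all particles have passed the origin converges to the product of a Tracy--Widom and a Gaussian distribution function. We know of no earlier proof of convergence to the KPZ fixed point for interacting modes at fixed asymmetry.

\subsection{Normal modes and the KPZ fixed point}
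Theorem \ref{thm:main} establishes the decoupling hypothesis at the level of processes, for every number of classes and all positive rates of the form $a_i-b_j$. The rescaled normal modes converge jointly, at any finite set of times and locally uniformly in space, to KPZ fixed points driven by independent copies of DL. The initial condition may be deterministic or random, and the scaling constants are explicit. Corollary \ref{cor:eq} treats the equilibrium of the models with rates $v_i-v_j$. It gives independent Baik--Rains limits for the integrated currents and, in weak form, the diagonal correlation matrix predicted in \cite{FSS,Spohn}.

\subsection{Interchangeability in place of the basic coupling}
Split the classes into fast and slow ones. If only fast particles overtook, and they overtook only slow ones, the process would be an inhomogeneous last-passage percolation (LPP) model. An exchange of two fast particles permutes two columns of this model, and an exchange of two slow particles permutes two rows. By Weber's interchangeability theorem for queues \cite{Weber}, neither changes the law of the passage time. Interchangeability is a main tool in \cite{FS,BSS,BEMSS}. Maga and T\'oth \cite{MT} have shown that forbidding fast--fast and slow--slow exchanges leaves the law of the sorting time of a finite multispecies system unchanged, and have thereby expressed sorting times through LPP. That principle is also the starting point here.

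A normal mode of the infinite system is not a sorting time. It involves the currents of all classes, and the other modes can move these by much more than the KPZ scale. We proceed in three steps. Section \ref{sec:words} bounds the law of the current vector by LPP probabilities from both sides, and Section \ref{sec:coarse} deduces a maximum principle and an approximate Hopf--Lax formula. Section \ref{sec:static} attaches an LPP problem to a window around each characteristic and finds its scaling limit. Section \ref{sec:mart} shows that the laws of these passage times evolve as martingales, up to negligible errors. Different modes have disjoint windows, and this gives their independence. The facts about LPP are collected in Appendix \ref{app}.

\subsection{Notation and conventions}
The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $|m|=\sum_i|m_i|$. The exponential distribution of rate $r$ is $\Exp(r)$. The space $C(\R)$ carries the topology of locally uniform convergence, and $\Rightarrow$ denotes convergence in distribution. The \emph{cut} $x\in\Z$ is the bond between sites $x$ and $x+1$.

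The scaling parameter is $N$. Positive constants $C,c$ do not depend on $N$ and may differ between occurrences. A quantity is \emph{negligible} if it is at most $C\exp(-N^c)$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We intersect polynomially many such events without comment.

\section{KPZ fixed point limit of the normal modes}\label{sec:main}

\subsection{TASEP with additive rates}
Fix $n\ge2$ and real numbers $a_1,\dots,a_{n-1}$ and $b_2,\dots,b_n$ such that
\begin{equation}\label{rates}
r(i,j)=a_i-b_j>0\qquad\text{for all } 1\le i<j\le n .
\end{equation}
A configuration $\eta\in\{1,\dots,n\}^\Z$ has one particle at each site, so holes count as one of the classes. If $(\eta(x),\eta(x+1))=(i,j)$ with $i<j$, the two particles exchange places at rate $r(i,j)$. There are no other moves.

The choice $a_i=1$, $b_j=0$ is the usual multiclass TASEP. For $n=3$ any three positive rates have the form \eqref{rates}, which gives the totally asymmetric AHR model. The choice $a_i=b_i=v_i$ with $v_1>\dots>v_n$ is Karimipour's model, for which i.i.d.\ configurations are stationary \cite{Kar}.

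The height function $H(x,t)\in\Z^n$ is defined by $H(0,0)=0$, by
\[
H(x,t)-H(x-1,t)=e_{\eta_t(x)},
\]
and by the rule that an exchange $(i,j)\to(j,i)$ across cut $x$ adds $e_j-e_i$ to $H(x,\cdot)$ and changes no other height. The coordinates of $H(x,t)$ sum to $x$. We give a class $i$ particle at site $x$ the \emph{label} $H_i(x,t)$. The label of a particle does not change in time.

\subsection{Normal modes}
Fix a density vector $\rho\in(0,1)^n$ with $\sum_i\rho_i=1$. For $1\le k\le n-1$ and $z$ in the interval $I_k=(\max_{j>k}b_j,\,\min_{i\le k}a_i)$, define $s^k(z)\in\R^n$ by
\[
s^k_i(z)=\frac1{a_i-z}\quad(i\le k),\qquad\quad s^k_j(z)=\frac1{b_j-z}\quad(j>k).
\]
The function $z\mapsto\rho\cdot s^k(z)$ increases from $-\infty$ to $\infty$ on $I_k$. Let $z_k$ be its zero. Put $s^k=s^k(z_k)$ and $s^0=s^n=0$. Define
\[
P^k_d(m)=\sum_{i=1}^n m_i\,(s^k_i)^d\quad(d=1,2,3),\qquad
\Oo_k=\{m\in\R^n: m_i\ge0\ge m_j\text{ for } i\le k<j\}.
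\]
On the orthant $\Oo_k$ we have $c|m|\le P^k_1(m)\le C|m|$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}[label={\rm(\roman*)}]
\item We have $z_1>\dots>z_{n-1}$, and $(1,\dots,1),s^1,\dots,s^{n-1}$ is a basis of $\R^n$. In particular, there is a unique $J\in\R^n$ with $\sum_iJ_i=0$ and $J\cdot s^k=1$ for $1\le k\le n-1$.
\item For $m\in\Oo_k$,
\begin{align*}
m_k=0\ &\Longrightarrow\ \phantom{-}P_2^k(m)\le C\bigl(m\cdot(s^{k-1}-s^k)\bigr)^+-cP^k_1(m),\\
m_{k+1}=0\ &\Longrightarrow\ -P_2^k(m)\le C\bigl(m\cdot(s^{k+1}-s^k)\bigr)^+-cP^k_1(m).
\end{align*}
\item Let $V_i=J_i/\rho_i$ and $\lambda_k=P_2^k(J)/P_2^k(\rho)$. Then $V_1>\lambda_1>V_2>\dots>\lambda_{n-1}>V_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $z_k\in I_{k+1}$, then $\rho\cdot s^{k+1}(z_k)>\rho\cdot s^k(z_k)=0$, so $z_{k+1}<z_k$. Otherwise $z_k\ge a_{k+1}>z_{k+1}$. It follows that $s^{i-1}_j>s^i_j$ whenever $j\ne i$. Suppose $D\cdot s^k=0$ for all $k$. After subtracting a multiple of $\rho$, we may assume that $D\ge0$ and $D_i=0$ for some $i$. Then $D\cdot(s^{i-1}-s^i)=0$ forces $D=0$. So the vectors orthogonal to all $s^k$ are the multiples of $\rho$, and $\rho$ is not orthogonal to $(1,\dots,1)$.

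(ii) Let $m_k=0$. If $k=1$, then $m\le0$ and the claim is clear. Let $k\ge2$. For $i\ne k$, the function $|s^k_i(z)|$ extends by the same formula to a strictly convex function on $[z_k,z_{k-1}]$, with value $|s_i^{k-1}|$ at $z_{k-1}$. This value exceeds the tangent line at $z_k$ by at least $c|s_i^k|$. Summing with weights $|m_i|$ gives
\[
m\cdot s^{k-1}\ge(1+c)P_1^k(m)+(z_{k-1}-z_k)P_2^k(m).
\]
This is the first claim, and the second is symmetric.

(iii) The set of parameters $(a,b,\rho)$ is convex, and $V$ depends on them continuously. The subset on which $V_1>\dots>V_n$ is relatively open. It contains Karimipour's model, where $V_i=v_i-\rho\cdot v$. We show that it is relatively closed, and hence is the whole set.

At a limit point $V$ is nonincreasing. Suppose $V_i=V_{i+1}$ and put $m=J-V_i\rho$. The function
\[
\psi(z)=\sum_{j<i}\frac{|m_j|}{a_j-z}+\sum_{j>i+1}\frac{|m_j|}{z-b_j}
\]
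equals $1$ at each of $z_{i-1},z_i,z_{i+1}$ that is defined. Hence $m\ne0$, so $n\ge3$ and $\psi$ is strictly convex on an interval containing these points. If $1<i<n-1$, it takes one value three times. If $i=1$ or $i=n-1$, it is strictly monotone and takes one value twice. Both are impossible.

Finally, (ii) applied to $J-V_k\rho$ and to $J-V_{k+1}\rho$ gives $V_{k+1}<\lambda_k<V_k$.
\end{proof}

Proposition \ref{prop:max} will show that $J$ is the current at density $\rho$. For $n=3$, the formulas for $J$ and $\lambda_k$ agree with those of \cite{Can08,CZ}. Set
\begin{equation}\label{consts}
\sigma_k^2=P_2^k(\rho),\qquad \mu^k=J-\lambda_k\rho,\qquad \kappa_k=P_3^k(\mu^k).
\end{equation}
By part (iii), $\mu^k$ lies in the interior of $\Oo_k$, so $\kappa_k>0$. Also $P_1^k(\mu^k)=1$ and $P_2^k(\mu^k)=0$. The height function of the $k$th \emph{normal mode} is
\[
h_k(x,t)=s^k\cdot H(x,t)+t,
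\]
extended to real $x$ by linear interpolation. By part (i),
\begin{equation}\label{equiv}
c\,|H(x,t)-\rho x+Jt|\le\max_k|h_k(x,t)|\le C\,|H(x,t)-\rho x+Jt|\qquad(x\in\Z).
\end{equation}

\subsection{The KPZ fixed point}
The directed landscape \cite{DOV} is a random continuous function $\Ll(x,\tau;y,\tau')$, defined for $\tau<\tau'$. Its increments over disjoint time intervals are independent, and
\begin{equation}\label{comp}
\Ll(x,\tau;y,\tau'')=\max_{u\in\R}\{\Ll(x,\tau;u,\tau')+\Ll(u,\tau';y,\tau'')\}\qquad(\tau<\tau'<\tau'').
\end{equation}
Let $\UC$ be the set of upper semicontinuous $f:\R\to[-\infty,\infty)$, not identically $-\infty$, such that $\sup_x f(x)/(1+|x|)<\infty$. We give it the topology of local convergence of hypographs. Thus $f^N\to f$ means that for each $x$ we have $\limsup f^N(x_N)\le f(x)$ for all $x_N\to x$, and $f^N(x_N)\to f(x)$ for some $x_N\to x$. The KPZ fixed point started from $f\in\UC$ can be realized \cite{NQR} as
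\[
\hh(x,\tau;f,\Ll)=\sup_{y\in\R}\{f(y)+\Ll(y,0;x,\tau)\}.
\]

\subsection{Scaling limit of the normal modes}
Each mode is rescaled in its own moving frame:
\begin{equation}\label{scaled}
\hh_k^N(x,\tau)=N^{-1/3}\,h_k\bigl(\lambda_kN\tau+2\sigma_k^{-2}N^{2/3}x,\ N\tau\bigr).
\end{equation}
To control the configuration far from the characteristics we use
\[
A^N_K(\tau)=\max_k\ \max_{x\in\Z,\,|x|\le KN}\ \max\Bigl\{\frac{|h_k(x,N\tau)|}{N^{0.52}},\ \frac{h_k(x,N\tau)}{N^{1/3}+N^{-1/3}|x-\lambda_kN\tau|}\Bigr\}.
\]
A bound on the first ratio says that the density is close to $\rho$. The exponent $0.52$ is not optimal, and is chosen to allow diffusive fluctuations. A bound on the second ratio is the usual linear upper bound on $\hh^N_k$.

\begin{theorem}\label{thm:main}
Assume \eqref{rates}. For each $N$, start the process from a possibly random configuration. Suppose that $\{A_K^N(0)\}_N$ is tight for every $K$ and that
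\[
\bigl(\hh^N_k(\cdot,0)\bigr)_{1\le k\le n-1}\Rightarrow(f_k)_{1\le k\le n-1}\quad\text{in }\UC^{n-1}.
\]
Let $\Ll_1,\dots,\Ll_{n-1}$ be directed landscapes, independent of each other and of $(f_k)_k$. Then for every finite set $\mathcal T\subset(0,\infty)$, jointly with the initial data,
\[
\bigl(\hh^N_k(\cdot,\tau)\bigr)_{1\le k\le n-1,\ \tau\in\mathcal T}\ \Rightarrow\ \bigl(\hh(\cdot,\kappa_k\tau;f_k,\Ll_k)\bigr)_{1\le k\le n-1,\ \tau\in\mathcal T}
\]
in the product of the spaces $C(\R)$.
\end{theorem}

Two examples satisfy the hypotheses for all rates \eqref{rates}. If $H(x,0)-\rho x$ is bounded, as for a periodic configuration, then all $f_k=0$ and the limits are independent flat KPZ fixed points. If the initial configuration is i.i.d.\ with law $\rho$, then $h_k(\cdot,0)$ is a centered random walk with bounded steps of variance $\sigma_k^2$. Kolmogorov's inequality on dyadic scales gives the tightness of $A_K^N(0)$. By Donsker's theorem the $f_k$ are jointly Gaussian two-sided Brownian motions of variance $2$.

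For the equilibrium statement, let $g(x)$ be the variance of $\hh(x,1;f,\Ll)$ when $f$ is such a Brownian motion. The Pr\"ahofer--Spohn function \cite{PS} is $f_{\rm KPZ}=g''/4$, and $\hh(0,1;f,\Ll)$ has the Baik--Rains distribution \cite{BR}. For $\varphi\in C_c^\infty(\R)$, the fluctuation field of mode $k$ is
\[
\mathcal Y^N_k(\varphi,\tau)=2^{-1/2}\int\varphi(x)\,\partial_x\hh_k^N(x,\tau)\,dx .
\]

\begin{corollary}\label{cor:eq}
Let $r(i,j)=v_i-v_j$ with $v_1>\dots>v_n$, and start from the stationary i.i.d.\ configuration with law $\rho$. Then $\lambda_k=z_k-\rho\cdot v$ and $\kappa_k=\sigma_k^2$, and the limits in Theorem \ref{thm:main} are independent stationary KPZ fixed points. In particular, the variables $(\sigma_k^2t)^{-1/3}h_k(\lambda_kt,t)$ converge jointly, as $t\to\infty$, to independent Baik--Rains variables. For $\varphi,\psi\in C^\infty_c(\R)$ and $\tau>0$,
\[
\lim_{N\to\infty}\E\bigl[\mathcal Y^N_k(\varphi,\tau)\,\mathcal Y^N_l(\psi,0)\bigr]
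=\frac{\mathbf 1_{k=l}}{(\sigma_k^2\tau)^{2/3}}\iint\varphi(x)\psi(y)\,f_{\rm KPZ}\Bigl(\frac{x-y}{(\sigma_k^2\tau)^{2/3}}\Bigr)\,dx\,dy .
\]
\end{corollary}

The modes in the corollary do interact. Write a density vector as $\rho+\delta\rho$ and put $\phi_k=s^k\cdot\delta\rho/\sigma_k$. In these variables the conservation laws read
\[
\partial_t\phi_k+\partial_x\Bigl(\lambda_k\phi_k-\phi_k\sum_{l}\sigma_l^{-1}\phi_l\Bigr)=0 .
\]
For the self-coupling $\sigma_k^{-1}$, the theory of \cite{Spohn} predicts a peak of width $(2\sqrt2\,t/\sigma_k)^{2/3}$. This equals the width $2\sigma_k^{-2}(\sigma_k^2t)^{2/3}$ found in the corollary. The theorem and the corollary are proved at the end of Section \ref{sec:mart}.

\subsection{Beyond additive rates}
The proof needs total asymmetry and the additive form \eqref{rates}. We expect the conclusion to hold without them whenever the hydrodynamic equations are strictly hyperbolic and genuinely nonlinear, but our method does not reach that case. For rates \eqref{rates} whose stationary distributions are not product measures, we have not verified the hypotheses of Theorem \ref{thm:main} for the stationary initial condition.

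\section{Words and passage times}\label{sec:words}

Fix $k$. Call the classes $1,\dots,k$ \emph{fast} and the others \emph{slow}. When only this mode is involved, we drop the index $k$ from $s^k,P_d^k,\sigma_k,\lambda_k,\mu^k,\kappa_k,h_k$ and $\hh_k^N$.

\subsection{The passage time of a word}
A \emph{word} $w$ is a finite sequence of classes. A \emph{cell} of $w$ is a pair formed by a fast letter and a slow letter somewhere to its right. We index columns by the fast letters read from right to left, and rows by the slow letters read from left to right. Cells are then ordered coordinatewise. A cell with classes $(i,j)$ gets an $\Exp(a_i-b_j)$ weight, independently of the others. Let $G(w)$ be the maximal weight of a chain of cells, and $0$ if there are no cells.

Fix $\nu_0\ge0$. If the first $\nu_0+1$ letters of $w$ are fast, then for $0\le\nu\le\nu_0$ we let $G_\nu(w)$ be the same maximum with the columns of the first $\nu$ letters removed. These variables use common weights. We need three elementary facts.
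\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} Each cut of $w$ determines a rectangle of cells, formed by the fast letters on its left and the slow letters on its right. Every chain lies in such a rectangle. So $G(w)$ is the maximum over cuts of the passage times of these rectangles.
\item\label{G2} Deleting a letter removes cells. So does exchanging a fast letter with a slow right neighbor. Neither operation increases $G$.
\item\label{G3} Let $\Aa$ be the generator of the Markov chain on words in which only fast--slow neighbors exchange places, at rates $r(i,j)$. A pair becomes adjacent when all cells below its cell have been removed. Hence, as in Rost's correspondence \cite{Rost}, $G(w)$ is the time at which this chain runs out of cells, and $G_\nu(w)$ is the time at which it runs out of cells outside the $\nu$ removed columns.
\end{enumerate}
By \ref{G3}, the function $F(w,t)=\Pp(G(w)\le t)$ satisfies $\partial_tF=\Aa F$. For a bounded continuous $\phi$, conditioning on the first jump likewise shows that
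\begin{equation}\label{back}
u(w,t)=\E\,\phi\bigl((G_\nu(w)+t)_{0\le\nu\le\nu_0}\bigr)\quad\text{satisfies}\quad\partial_tu+\Aa u=0
\end{equation}
at every such word that contains a slow letter. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}[Interchangeability]\label{lem:inter}
Exchanging two adjacent fast letters, or two adjacent slow letters, preserves the law of $G(w)$. If neither letter is among the first $\nu_0$, it preserves the joint law of $(G_\nu(w))_{0\le\nu\le\nu_0}$.
\end{lemma}

For $m\in\Oo_k\cap\Z^n$, let $G[m]$ be the passage time of a word with $|m_i|$ letters of each class $i$, in which all fast letters precede all slow ones. By Lemma \ref{lem:inter}, its law depends only on $m$.

\begin{lemma}\label{lem:tail}
Fix $C_0$ and a compact subset of $I_k$. For $z$ in this subset, $M\ge1$, $v\ge0$, and $m\in\Oo_k\cap\Z^n$ with $|m|\le M$,
\begin{align}
\Pp\bigl(G[m]\ge m\cdot s(z)+vM^{1/3}\bigr)&\le Ce^{-cv},\label{up}\\
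\Pp\bigl(G[m]\le m\cdot s(z)-vM^{1/3}\bigr)&\le Ce^{-cv}\qquad\text{if } |m\cdot s'(z)|\le C_0.\label{low}
\end{align}
\end{lemma}

Note that $m\cdot s'(z_k)=P_2(m)$. If $z=z_k-c'P_2(m)/M$ with $c'$ small, Taylor's formula gives $m\cdot s(z)\le P_1(m)-cP_2(m)^2/M$. Therefore
\begin{equation}\label{up2}
\Pp\bigl(G[m]\ge P_1(m)-cP_2(m)^2/M+vM^{1/3}\bigr)\le Ce^{-cv}.
\end{equation}

\subsection{Two bounds for the height vector}

\begin{proposition}\label{prop:two}
Start the process at time $t$ from a deterministic height function in which every class appears infinitely often in both directions. Let $B\in\Z^n$, $x=\sum_iB_i$ and $m(y)=H(y,t)-B$. Put $\bar e=\sum_{i\le k}e_i-\sum_{j>k}e_j$. Then for $T\ge0$,
\begin{align}
\Pp\bigl(H(x,t+T)=B\bigr)&\le\Pp\bigl(G[m(y)]\le T\bigr)\quad\text{for each $y$ with } m(y)\in\Oo_k,\label{twoA}\\
\Pp\bigl(H(x,t+T)=B\bigr)&\le\sum_{y:\,m(y)\in\Oo_k}\Pp\bigl(G[m(y)+\bar e]>T\bigr).\label{twoB}
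\end{align}
\end{proposition}

\begin{proof}
We may take $t=0$. Call a class $i$ particle \emph{left} if its label is at most $B_i$, and \emph{right} otherwise. On the event $\mathcal E=\{H(x,T)=B\}$, the left particles occupy exactly the sites $\le x$ at time $T$.

For \eqref{twoA}, follow the right fast particles that start at sites $\le y$ and the left slow particles that start at sites $>y$. Let $W_\theta$ be the word they form at time $\theta$. Then $G(W_0)$ has the law of $G[m(y)]$, and on $\mathcal E$ the word $W_T$ has no cells. The word changes only by exchanges of adjacent letters. Fast--fast and slow--slow exchanges do not change $F$, by Lemma \ref{lem:inter}. A fast--slow exchange occurs either at its rate in $\Aa$ or, when other particles lie between the two, at rate zero. By \ref{G2}, each term of $\Aa F$ is nonnegative. Hence $F(W_\theta,T-\theta)$ is a supermartingale, and $\Pp(\mathcal E)\le\E F(W_T,0)\le F(W_0,T)$.

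For \eqref{twoB}, let $p_\theta$ be the position of the rightmost left fast particle, and $q_\theta$ that of the leftmost right slow particle. A slow particle never overtakes a fast one, so on $\mathcal E$ we have $p_\theta<q_\theta$ for all $\theta\le T$. We may thus assume $p_0<q_0$. While $p_\theta<q_\theta$, let $W_\theta$ be the word formed by
\begin{itemize}
\item the particles of each fast class $i$ that have labels $\ge B_i$ and lie to the left of $q_\theta$, and
\item the particles of each slow class $j$ that have labels $\le B_j+1$ and lie to the right of $p_\theta$.
\end{itemize}
Afterwards let $W_\theta$ be empty. This finite set of particles can only shrink, again because slow particles do not overtake fast ones. It contains every particle in $[p_\theta,q_\theta]$. Its other members are fast particles on the left of this interval and slow particles on the right.

Therefore every fast--slow pair of neighbors in $W_\theta$ is a pair of neighbors on the lattice, and is exchanged at exactly its rate in $\Aa$. All other changes of the word are fast--fast exchanges, slow--slow exchanges and deletions, and these do not decrease $F$. So $F(W_\theta,T-\theta)$ is a submartingale. On $\mathcal E$ the word $W_T$ has a cell and $F(W_T,0)=0$. Thus $\Pp(\mathcal E)\le\Pp(G(W_0)>T)$.

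In \ref{G1} for $W_0$ only the cuts $p_0\le y<q_0$ matter. These are the cuts with $m(y)\in\Oo_k$, and the rectangle of cut $y$ has passage time distributed as $G[m(y)+\bar e]$. A union bound finishes the proof.
\end{proof}

\section{Estimates above the KPZ scale}\label{sec:coarse}

From here until the proof of Theorem \ref{thm:main}, fix $0\le\tau_0<\tau_1$ and put $t_0=N\tau_0$ and $t_1=N\tau_1$. The process starts at time $t_0$ from a deterministic height function. We assume that for some constant $A$, all $k$ and all $x\in\Z$,
\begin{equation}\label{stand}
|h_k(x,t_0)|\le AN^{0.52},\qquad h_k(x,t_0)\le A\bigl(N^{1/3}+N^{-1/3}|x-\lambda_kt_0|\bigr),\qquad \hh^N_k(\cdot,\tau_0)\to f_k\in\UC .
\end{equation}
Constants may depend on $A,\tau_0,\tau_1$, and $N$ is large.

\subsection{A maximum principle}

\begin{proposition}\label{prop:max}
There is a constant $C_1$ such that, w.o.p.,
\begin{equation}\label{reg}
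|H(x,t)-\rho x+Jt|\le C_1N^{0.52}\quad\text{for all integers } |x|\le N^2
\end{equation}
holds for all $t\in[t_0,t_1]$.
\end{proposition}

\begin{proof}
The rates are bounded. So w.o.p.\ none of these cuts sees more than $N^{0.1}$ exchanges in any unit time interval. It therefore suffices to treat fixed $x$ and $t=t_0+T$, and polynomially many values $B$ of $H(x,t)$. Take $B$ with $\Pp(H(x,t)=B)>0$, and put $\gamma_l=s^l\cdot B+t$ and $m(y)=H(y,t_0)-B$. By \eqref{stand},
\begin{equation}\label{lin}
|m(y)\cdot s^l-(T-\gamma_l)|\le AN^{0.52}\qquad\text{for all $y$ and } 1\le l\le n-1.
\end{equation}
By \eqref{equiv}, it is enough to show that $\Pp(H(x,t)=B)$ is negligible when $\max_l|\gamma_l|>C_2N^{0.52}$, for a large constant $C_2$.

Suppose $\gamma_k>C_2N^{0.52}$ for some $k$. If $m(y)\in\Oo_k$, then $P_1(m(y)+\bar e)\le T-N^{0.52}$, and in particular $|m(y)|\le CN$. There are at most $CN$ such $y$. By \eqref{up}, the bound \eqref{twoB} is negligible.

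Otherwise, choose $k$ to minimize $\gamma_k$, so that $\gamma_k<-C_2N^{0.52}$. The cuts with $m(y)\in\Oo_k$ form an interval $[p,q]$, which is nonempty by \eqref{twoB}. We claim that $m_k(p)=0$. By minimality of $p$, the particle at site $p$ has a fast class $i$ with $m_i(p-1)=-1$. If $i=k$, the claim follows. If $i<k$ and $m_k(p)>0$, then a class $k$ particle starts to the left of this particle and ends to its right, which is impossible. In the same way $m_{k+1}(q)=0$.

By \eqref{lin} and the choice of $k$, we have $m(y)\cdot(s^{k\pm1}-s^k)\le2AN^{0.52}$ and $P_1(m(y))\ge(C_2-A)N^{0.52}$. For $C_2$ large, Lemma \ref{lem:alg}(ii) now gives $P_2(m(p))\le0\le P_2(m(q))$. Since $P_2(m(y))$ has bounded increments, some $y\in[p,q]$ has $|P_2(m(y))|\le C$. For this $y$, we have $P_1(m(y))\ge T+|\gamma_k|/2$ and $|m(y)|\le C(N+|\gamma_k|)$. By \eqref{low}, the bound \eqref{twoA} is negligible.
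\end{proof}

Call a height function \emph{regular at time $t$} if it satisfies \eqref{reg} with $2C_1$ in place of $C_1$.

\subsection{An approximate Hopf--Lax formula}
Fix $k$ again, and define
\[
Q_T(\xi)=\frac{\xi^2}{4\kappa T},\qquad\delta_T=T^{1/3}N^{0.01}.
\]
For $T=N^{0.95}$ we have $N^{0.32}\ll\delta_T\ll N^{1/3}$.

\begin{lemma}\label{lem:par}
Let $N^{0.95}\le T\le CN$. Let $m\in\Z^n$ satisfy $|m-T\mu-\zeta\rho|\le CN^{0.7}$ for some $\zeta\in\R$, and put $Q=Q_T(P_2(m))$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $Q\le N^{0.53}$, then $m\in\Oo_k$ and $|G[m]-P_1(m)+Q|\le\delta_T$ w.o.p.
\item If $Q>N^{0.53}$ and $m\in\Oo_k$, then $G[m]\le P_1(m)-cN^{0.53}$ w.o.p.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), the condition $m\in\Oo_k$ forces $|\zeta|\le CT$. So \eqref{up2} applies with $M=CT$.

For (i), let $\Delta=T^{1/2}N^{0.265}$, so that $N^{0.74}\le\Delta=o(T)$. We have $|P_2(m)|\le C\Delta$ and $P_2(m)=\sigma^2\zeta+O(N^{0.7})$. Hence $|m-T\mu|\le C\Delta$ and $m\in\Oo_k$. At $z_k$, the function $z\mapsto m\cdot s(z)$ has first derivative $P_2(m)$ and second derivative $2P_3(m)=2\kappa T+O(\Delta)$. Its third derivative is $O(T)$ near $z_k$. So it has a critical point within $C\Delta/T$ of $z_k$, where its value is $P_1(m)-Q+O(\Delta^3/T^2)$. Since $\Delta^3/T^2\le N^{0.32}$, Lemma \ref{lem:tail} at this point gives the claim.
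\end{proof}

The natural space coordinate for the mode is $X(y,t)=P_2(H(y,t))$. Its increments in $y$ lie between two positive constants. For a regular height function and $|y|\le N^2$,
\begin{equation}\label{Xcoord}
X(y,t)=\sigma^2(y-\lambda t)+O(N^{0.52}),\qquad h(y,t)=O(N^{0.52}).
\end{equation}
Define
\[
\Phi_{t,T}(\xi)=\max_{y\in\Z,\,|y|\le N^2}\bigl\{h(y,t)-Q_T(X(y,t)-\xi)\bigr\}.
\]
Let the height function be regular, $|\xi|\le CN^{3/2}$ and $T\ge N^{0.95}$. Some cut has $X(y,t)=\xi+O(1)$, so every maximizer satisfies $Q_T(X(y,t)-\xi)\le CN^{0.52}$. In particular, a bounded change of $\xi$ changes $\Phi_{t,T}(\xi)$ by a bounded amount.

\begin{proposition}\label{prop:HL}
Let $t_0\le t<t+T\le t_1$ with $T\ge N^{0.95}$. W.o.p., for all integers $|x|\le N^{3/2}$,
\[
\bigl|h(x,t+T)-\Phi_{t,T}\bigl(X(x,t+T)\bigr)\bigr|\le2\delta_T .
\]
\end{proposition}

\begin{proof}
Condition on a regular $H(\cdot,t)$. By Proposition \ref{prop:max}, we need only consider values $B=\rho x-J(t+T)+O(N^{0.52})$ of $H(x,t+T)$. Put $\gamma=P_1(B)+t+T$, $\Phi=\Phi_{t,T}(P_2(B))$ and $m(y)=H(y,t)-B$. For $|y|\le N^2$, the vectors $m(y)$ and $m(y)+\bar e$ have the form required in Lemma \ref{lem:par}, and
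\[
P_1(m(y))-T=h(y,t)-\gamma=O(N^{0.52}),\qquad P_2(m(y))=X(y,t)-P_2(B).
\]
Since $m(y)$ is monotone in $y$, all cuts with $m(y)\in\Oo_k$ lie within $CN$ of $x$.

Suppose $\gamma<\Phi-2\delta_T$, and let $y$ be a maximizer in $\Phi$. Lemma \ref{lem:par}(i) gives $G[m(y)]>T$ w.o.p., so \eqref{twoA} is negligible. Suppose $\gamma>\Phi+2\delta_T$. For each $y$ with $m(y)\in\Oo_k$, either case of Lemma \ref{lem:par} gives $G[m(y)+\bar e]\le T$ w.o.p., so \eqref{twoB} is negligible. Now sum over $B$ and $x$.
\end{proof}

The \emph{profile} at time $t$ is the function that takes the value $N^{-1/3}h(y,t)$ at the point $X(y,t)/(2N^{2/3})$, for $y$ in a stated range of cuts, and equals $-\infty$ elsewhere. For a regular height function, \eqref{Xcoord} shows that this coordinate differs from the one in \eqref{scaled} by $o(1)$. So the profile at time $t_0$, over all cuts, converges to $f_k$ and has a linear upper bound that is uniform in $N$.

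\begin{lemma}\label{lem:smooth}
Let $g^N\to f$ in $\UC$ with $g^N(x)\le A'(1+|x|)$, and let $\beta_N\to\infty$. Suppose that, uniformly in $x$,
\[
\tilde g^N(x)\le\sup_y\{g^N(y)-\beta_N(x-y)^2\}+o(1).
\]
Suppose also that for each bounded sequence $y_N$ there is $x_N=y_N+o(1)$ with $\tilde g^N(x_N)\ge g^N(y_N)-o(1)$. Then $\tilde g^N\to f$, and $\tilde g^N(x)\le(A'+1)(1+|x|)$ for large $N$.
\end{lemma}

\begin{proof}
The supremum is at most $A'(1+|x|)+A'^2/(4\beta_N)$. For bounded $x$ and fixed $\epsilon>0$, its part over $|y-x|\ge\epsilon$ tends to $-\infty$. This gives the upper bound in the definition of convergence. The second hypothesis supplies the sequences along which the limit is attained.
\end{proof}

\section{Passage times of windows}\label{sec:static}

\subsection{The word of a window}
Fix $k$ and set
\[
t_0^+=t_0+N^{0.95},\qquad t_1^-=t_1-N^{0.95},\qquad L=\fl{N^{0.8}},\qquad R=\fl{N^{0.7}}.
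\]
For $0\le\nu\le\nu_0=2R$ define, with the floor taken in each coordinate,
\[
B^\nu=\fl{-t_1\mu}+(\nu-R)e_k,\qquad\xi_\nu=P_2(B^\nu)=(\nu-R)(s_k)^2+O(1).
\]
Let $H$ be regular at a time $t\in[t_0^+,t_1^-]$, with configuration $\eta$. For cuts $y$ with $|y-\lambda t|\le2L$,
\begin{equation}\label{mnu}
m^\nu(y):=H(y)-B^\nu=(t_1-t)\mu+(y-\lambda t)\rho+O(N^{0.7}).
\end{equation}
This vector lies in $\Oo_k$, and all its coordinates have absolute value at least $cN^{0.95}$. A \emph{window} at time $t$ is an interval of cuts $[p,q]$ such that $\lambda t-p$ and $q-\lambda t$ lie in $[L/2,2L]$. Its word is
\[
W(H;p,q)=k^{m^0_k(p)}\cdots1^{m_1^0(p)}\ \ \eta(p+1)\cdots\eta(q)\ \ (k+1)^{|m^0_{k+1}(q)|}\cdots n^{|m^0_n(q)|},
\]
where exponents denote repetition of a letter. By \ref{G1}, the passage time $G_\nu$ of this word is a maximum over the cuts $y\in[p,q]$, and the term of cut $y$ has the law of $G[m^\nu(y)]$. Put
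\[
Y_\nu(W,t)=G_\nu(W)+t+P_1(B^\nu),\qquad Y(W,t)=(Y_\nu(W,t))_{0\le\nu\le2R}.
\]

\begin{lemma}\label{lem:window}
Let $H$ be regular at time $t\in[t_0^+,t_1^-]$, let $[p,q]$ be a window, and let $W=W(H;p,q)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item W.o.p., for all $\nu$, every maximizing cut satisfies $|y-\lambda t|\le L/3$, and
\[
|Y_\nu(W,t)-\Phi_{t,t_1-t}(\xi_\nu)|\le\delta_{t_1-t}.
\]
\item Replacing $[p,q]$ by another window changes the law of $Y(W,t)$ by a negligible amount in total variation. So does a fast--slow exchange in $W$ across cut $p$ or cut $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $P_1(m^\nu(y))+t+P_1(B^\nu)=h(y,t)=O(N^{0.52})$ and $P_2(m^\nu(y))=X(y,t)-\xi_\nu$. Apply Lemma \ref{lem:par} with $T=t_1-t$. Some cut of the window has $P_2(m^\nu(y))=O(1)$, so w.o.p.\ no cut in case (ii) of that lemma is maximizing. The cuts in case (i) satisfy $|y-\lambda t|\le CN^{0.765}$, and they include the maximizers of $\Phi_{t,T}(\xi_\nu)$. This proves (i).

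For (ii) it suffices to compare nested windows $[p',q']\subset[p,q]$. Restricting the maximum to cuts in $[p',q']$ amounts to deleting the slow letters to the left of $p'$ and the fast letters to the right of $q'$. The resulting word becomes $W(H;p',q')$ through exchanges allowed by Lemma \ref{lem:inter}. By (i), w.o.p.\ the restriction changes no $Y_\nu$. An exchange across $p$ or $q$ removes one cell, which belongs only to the rectangle of that cut, so (i) applies again.
\end{proof}

\subsection{Scaling limit of the passage times}
Let $\widehat Y(W,t)\in C(\R)$ take the value $N^{-1/3}Y_\nu(W,t)$ at $\xi_\nu/(2N^{2/3})$. It is linear between these points and constant beyond them.

\begin{proposition}\label{prop:static}
For each $N$, let $H$ be a deterministic height function that is regular at time $t=t_0^+$, and let $W$ be the word of a window. Suppose that the profiles over the window converge to $f\in\UC$ and have a common linear upper bound. Then
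\[
\widehat Y(W,t)\Rightarrow\hh\bigl(\cdot,\kappa(\tau_1-\tau_0);f,\Ll\bigr)\quad\text{in } C(\R),
\]
and $\sup_x\widehat Y(W,t)(x)^+/(1+|x|)$ is tight.
\end{proposition}

\begin{proof}
Draw the cells of $W$ in the plane, giving a column of class $i$ width $(s_i)^2$ and a row of class $j$ height $(s_j)^2$. For a vertex $u$ of this grid, let $H(u)-B^0\in\Oo_k$ count the columns of each class to the right of $u$ and, with a minus sign, the rows of each class above $u$. The lower left corner $u_y$ of the rectangle of cut $y$ has $H(u_y)=H(y)$. The endpoint $u^\nu$ of $G_\nu$ lies on the top side and has $H(u^\nu)=B^\nu$. The level sets of $P_2(H(u))$ lie on lines of slope one. Put $\chi(u)=P_2(H(u))/(2N^{2/3})$.

For $u_y\le u\le u'$, the passage time $G(u,u')$ of the rectangle between $u$ and $u'$ has the law of $G[H(u)-H(u')]$. When a path of cells is split along a grid line, the two pieces share a row or a column. This moves an endpoint by one step and changes $P_1$ and $P_2$ by $O(1)$. We do not record these shifts.

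\emph{Step 1: localization.} By \eqref{up2}, w.o.p.\ for all $u_y\le u\le u^\nu$,
\[
G(u_y,u)+G(u,u^\nu)+t+P_1(B^\nu)\le h(y,t)-cN^{-1}\bigl(P_2(H(u))-\xi_\nu\bigr)^2+N^{0.35}.
\]
If $|P_2(H(u))|>N^{0.78}$, the right side is at most $-cN^{0.56}$. By Lemma \ref{lem:window}(i), $Y_\nu\ge-CN^{0.52}$ w.o.p. Hence w.o.p.\ all maximizing paths stay in the diagonal band $\{u:|P_2(H(u))|\le N^{0.78}\}$.

\emph{Step 2: homogeneous blocks.} The letters $\eta(p+1),\dots,\eta(q)$ account for the first $O(L)$ rows and columns. Let $\Gamma_0$ be a horizontal grid line at height about $C'L$, where $C'$ is so large that above $\Gamma_0$ the band avoids these rows and columns. The remaining rows and columns are sorted by class. By \eqref{mnu}, class $i$ occupies $(\tau_1-\tau_0)|\mu_i|N+o(N)$ of them.

Move $\fl{\epsilon N}$ columns of class $k$, not among the last $2R$, to the front of the sorted columns. By Lemma \ref{lem:inter} this preserves the law of $Y$, and Step 1 applies equally to the new word. For all but finitely many small $\epsilon>0$, the abscissae at which the class of the sorted columns changes differ by at least $cN$ from the ordinates at which the class of the sorted rows changes. Fix such an $\epsilon$.

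Let $\Gamma_1,\dots,\Gamma_{d-1}$ be the grid lines where these changes occur, in the order in which the band meets them, and let $\Gamma_d$ be the top side. From now on we only consider points of these lines that lie in the band. Between $\Gamma_{l-1}$ and $\Gamma_l$, the band runs for a length of order $N$ through a rectangular block with i.i.d.\ weights. These blocks are disjoint. For $u\in\Gamma_{l-1}$ and $u'\in\Gamma_l$, the ratio $P_3(H(u)-H(u'))/N$ converges uniformly to some $\theta_l>0$, and
\[
\theta_1+\dots+\theta_d=(\tau_1-\tau_0)P_3(\mu)=\kappa(\tau_1-\tau_0).
\]

\emph{Step 3: the first layer.} For $u\in\Gamma_0$ define
\[
g_0^N(\chi(u))=N^{-1/3}\bigl(\max_yG(u_y,u)+t+P_1(H(u))\bigr),
\]
and let $g_0^N=-\infty$ elsewhere. Let $g^N$ be the profile over the window. The rectangles here have $O(L)$ rows and columns. So \eqref{up2} gives, w.o.p.,
\[
g_0^N(x)\le\sup_{x'}\{g^N(x')-cN^{0.2}(x-x')^2\}+N^{-0.05}.
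\]
For a cut $y$ with $u_y$ in the band, choose $u\in\Gamma_0$ with $P_2(H(u))=P_2(H(y))+O(1)$. Then \eqref{low} gives $g_0^N(\chi(u))\ge g^N(\chi(u_y))-N^{-0.05}$ w.o.p. By the Borel--Cantelli lemma and Lemma \ref{lem:smooth}, almost surely $g_0^N\to f$, with a common linear upper bound for large $N$.

\emph{Step 4: composition.} For $u\in\Gamma_{l-1}$ and $u'\in\Gamma_l$ put
\[
S_l^N(\chi(u),\chi(u'))=N^{-1/3}\bigl(G(u,u')-P_1(H(u)-H(u'))\bigr).
\]
These functions are independent. By Theorem \ref{thm:hom}(iii), they converge in law, locally uniformly, to independent functions $S_l$ distributed as $\Ll(\cdot,0;\cdot,\theta_l)$.

The shape function of a block at $m=H(u)-H(u')$ is at most $m\cdot s(z)$ for every $z\in I_k$, and hence at most $P_1(m)-cP_2(m)^2/N$. Apply Theorem \ref{thm:hom}(ii) to the sets $\{\chi(u)\in[i,i+1]\}$ and $\{\chi(u')\in[j,j+1]\}$, with $v$ a large multiple of $1+|i|+|j|$, and sum over $i,j\in\Z$. We obtain tight random variables $Z^N$ such that
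\begin{equation}\label{Sbound}
S_l^N(x,x')\le Z^N(1+|x|+|x'|)-c(x-x')^2 .
\end{equation}

Define $g_l^N(x')=\max_x\{g_{l-1}^N(x)+S^N_l(x,x')\}$. By Step 1, w.o.p.\ $g_d^N(\chi(u^\nu))=N^{-1/3}Y_\nu+o(1)$ for all $\nu$. Along subsequences, Skorokhod's representation lets us assume that $S_l^N$ and $Z^N$ converge almost surely. Suppose that $g^N_{l-1}\to g_{l-1}$ in $\UC$ with a common linear upper bound, as Step 3 shows for $l=1$ with $g_0=f$. By \eqref{Sbound}, the functions $g_l^N$ have such a bound too. For bounded $x'$, comparison with a point where $g_{l-1}$ is finite shows that the maximizers $x$ stay bounded. Therefore $g_l^N$ converges, locally uniformly on its grid, to
\[
g_l(x')=\sup_x\{g_{l-1}(x)+S_l(x,x')\}.
\]
By \eqref{comp}, $g_d$ has the law of $\hh(\cdot,\kappa(\tau_1-\tau_0);f,\Ll)$. This proves both claims.
\end{proof}

\section{Decoupling of the modes}\label{sec:mart}

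\subsection{The product martingale}
We now consider all modes together. For $t\in[t_0^+,t_1^-]$, let $W^k_t$ be the word of mode $k$ built from $H(\cdot,t)$ and the window $[\fl{\lambda_kt}-L,\fl{\lambda_kt}+L]$. It is defined whenever $H(\cdot,t)$ is regular. The speeds $\lambda_k$ are distinct and $t\ge N^{0.95}\gg L$, so these windows are disjoint. Let $Y^k(t)=Y(W_t^k,t)$, computed with weights that are independent for different $k$ and independent of the particle system. Set $Y^k(t)=0$ if $H(\cdot,t)$ is not regular.

\begin{proposition}\label{prop:mart}
Uniformly over continuous functions $\phi_k:\R^{2R+1}\to[-1,1]$, the difference
\[
\E\prod_k\phi_k\bigl(Y^k(t_1^-)\bigr)-\E\prod_k\phi_k\bigl(Y^k(t_0^+)\bigr)
\]
is negligible.
\end{proposition}

\begin{proof}
Put $u_k(W,t)=\E\phi_k(Y(W,t))$, where the expectation is over the weights, and $U_t=\prod_ku_k(W^k_t,t)$. Let $\vartheta$ be the first time from $t_0^+$ on at which \eqref{reg} fails, or $t_1^-$ if this comes first. By Proposition \ref{prop:max}, $\vartheta=t_1^-$ w.o.p., and we may condition on a height function that satisfies \eqref{reg} at time $t_0^+$. Up to time $\vartheta$, the height function is regular and remains so after any one exchange.

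The variable $U_t$ is a function of time and of finitely many heights. We apply Dynkin's formula between the $O(N)$ deterministic times at which a window moves. At each of those times $U_t$ changes by a negligible amount, by Lemma \ref{lem:window}(ii). An exchange across cut $y$ changes only $H(y)$, so it affects at most one factor of $U_t$. It is thus enough to show that the drift of each factor is negligible. Let $[p,q]$ be the current window of mode $k$. The drift of $u_k(W_t^k,t)$ has the following parts.
\begin{itemize}
\item Fast--fast and slow--slow exchanges across cuts in $(p,q)$ contribute zero, by Lemma \ref{lem:inter}.
\item Fast--slow exchanges across cuts in $(p,q)$ contribute the corresponding terms of $\Aa u_k$. The only other possible terms of $\Aa u_k$ belong to the cuts $p$ and $q$ of the word. They are negligible by Lemma \ref{lem:window}(ii).
\item The time derivative contributes $-\Aa u_k$, by \eqref{back}.
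\item An exchange of particles across $p$ or $q$ leaves the word of the window $[p+1,q-1]$ unchanged. So its contribution is negligible, again by Lemma \ref{lem:window}(ii).
\end{itemize}
The total drift is negligible, and the time interval has length $O(N)$. Hence $\E U_\vartheta-\E U_{t_0^+}$ is negligible.
\end{proof}

\begin{proposition}\label{prop:step}
Under \eqref{stand},
\[
\bigl(\hh^N_k(\cdot,\tau_1)\bigr)_k\Rightarrow\bigl(\hh(\cdot,\kappa_k(\tau_1-\tau_0);f_k,\Ll_k)\bigr)_k\quad\text{in } C(\R)^{n-1},
\]
with independent $\Ll_k$. Moreover, $\{A^N_K(\tau_1)\}_N$ is tight for every $K$.
\end{proposition}

\begin{proof}
\emph{From $t_0$ to $t_0^+$.} Apply Proposition \ref{prop:HL} with $t=t_0$ and $T=N^{0.95}$, for which $\delta_T=o(N^{1/3})$. It gives the hypotheses of Lemma \ref{lem:smooth} with $\beta_N=N^{0.05}/\kappa_k$. So, almost surely, the profile of mode $k$ over its window at time $t_0^+$ converges to $f_k$ and has a common linear upper bound for large $N$. Given $H(\cdot,t_0^+)$, the vectors $Y^k(t_0^+)$ are independent. By Proposition \ref{prop:static}, their rescalings $\widehat Y^k(t_0^+)$ converge jointly to the independent limits in the statement, with tight linear upper bounds.

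\emph{From $t_0^+$ to $t_1^-$.} By Proposition \ref{prop:mart}, the same holds for the functions $\widehat Y^k(t_1^-)$.

\emph{From $t_1^-$ to $t_1$.} Fix $k$ and let $\Phi=\Phi_{t_1^-,N^{0.95}}$. By Lemma \ref{lem:window}(i) and Proposition \ref{prop:HL}, w.o.p.\ and uniformly in $\nu$ and $|x|\le N^{3/2}$,
\[
Y^k_\nu(t_1^-)=\Phi(\xi_\nu)+o(N^{1/3}),\qquad h_k(x,t_1)=\Phi(X(x,t_1))+o(N^{1/3}).
\]
If $|x-\lambda_kt_1|\le cN^{0.7}$, then by \eqref{Xcoord} some $\nu$ has $\xi_\nu=X(x,t_1)+O(1)$. It follows, using \eqref{Xcoord} again, that w.o.p.
\[
\hh_k^N(x,\tau_1)=\widehat Y^k(t_1^-)\bigl(x+o(1)\bigr)+o(1)\qquad\text{uniformly in } |x|\le cN^{1/30}.
\]
The limits are continuous, so this proves the convergence. It also gives a tight linear upper bound for $\hh^N_k(\cdot,\tau_1)$ on this range.

For the remaining sites in $[-KN,KN]$, use Proposition \ref{prop:HL} with $t=t_0$ and $T=t_1-t_0$. Together with \eqref{stand}, it gives $\hh^N_k(x,\tau_1)\le C(1+|x|)+CN^{0.01}$ w.o.p. This is at most $C(1+|x|)$ when $|x|\ge cN^{1/30}$. The first ratio in $A_K^N(\tau_1)$ is bounded w.o.p.\ by Proposition \ref{prop:max}.
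\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction along the times in $\{0\}\cup\mathcal T$. Let $\tau_0<\tau_1$ be consecutive times. Assume that the joint convergence holds up to $\tau_0$ and that $A^N_K(\tau_0)$ is tight for all $K$.

Fix $K>\tau_1\max_k|\lambda_k|$. The rates are bounded and local. So in the graphical construction there is $K'>K$ such that two height functions which agree on $[-K'N,K'N]$ at time $N\tau_0$ agree w.o.p.\ on $[-KN,KN]$ at time $N\tau_1$. Outside $[-K'N,K'N]$, replace the configuration at time $N\tau_0$ by a fixed one in which every interval contains each class $i$ with frequency $\rho_i$, up to a bounded number of particles. The new height function satisfies the two bounds in \eqref{stand} with $A\le C(1+A_{K'}^N(\tau_0))$.

Pass to a subsequence and use Skorokhod's representation, so that $A^N_{K'}(\tau_0)$ and the rescaled modes at the times up to $\tau_0$ converge almost surely. By the Markov property, Proposition \ref{prop:step} applies conditionally on the past. It shows that $A^N_K(\tau_1)$ is tight. It also shows that the conditional law of $(\hh_k^N(\cdot,\tau_1))_k$ converges to that of independent KPZ fixed points, started from the limits at time $\tau_0$ and run for times $\kappa_k(\tau_1-\tau_0)$. By \eqref{comp} and the independence of the increments of each $\Ll_k$, this is the transition law of the claimed limit.
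\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eq}]
Here $s_i^k=1/(v_i-z_k)$ for all $i$, and $J_i=\rho_i(v_i-\rho\cdot v)$. The vector $J-(z_k-\rho\cdot v)\rho$ has coordinates $\rho_i/s_i^k$, so $P_2^k$ vanishes on it. It is therefore $\mu^k$, and this gives $\lambda_k$ and $\kappa_k$. For $k\ne l$,
\[
\sum_i\rho_is_i^ks_i^l=\frac{\rho\cdot s^k-\rho\cdot s^l}{z_k-z_l}=0 .
\]
So the Brownian motions $f_k$ are independent, and the limits in Theorem \ref{thm:main} are independent.

By stationarity, $\mathcal Y_k^N(\varphi,\tau)$ is a sum of $O(N^{2/3})$ independent centered terms of size $O(N^{-1/3})$. Its fourth moment is thus bounded. It also equals $-2^{-1/2}\int\varphi'(x)\hh_k^N(x,\tau)\,dx$, so the covariances converge to those of the limit. These vanish for $k\ne l$.

For $k=l$ put $\theta=\sigma_k^2\tau$. By the translation and scaling invariance of the stationary KPZ fixed point, $\hh(x,\theta;f_k,\Ll_k)-f_k(y)$ has variance $\theta^{2/3}g(\theta^{-2/3}(x-y))$. Since $\varphi'$ and $\psi'$ integrate to zero, the limiting covariance is
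\[
-\frac14\iint\varphi'(x)\psi'(y)\,\theta^{2/3}g\bigl(\theta^{-2/3}(x-y)\bigr)\,dx\,dy .
\]
Two integrations by parts give the stated formula.
\end{proof}

\appendix

\section{Exponential last-passage percolation}\label{app}

\subsection{Homogeneous weights}
Let $\alpha,\beta>0$, and give the unit squares of $\Z^2$ i.i.d.\ $\Exp(\alpha^{-1}+\beta^{-1})$ weights. For vertices $u\le u'$, let $G(u,u')$ be the passage time of the rectangle between them. The shape function is
\[
\Lambda(p,q)=\frac{(\sqrt p+\sqrt q)^2}{\alpha^{-1}+\beta^{-1}}=\alpha p+\beta q-\frac{(\alpha\sqrt p-\beta\sqrt q)^2}{\alpha+\beta}.
\]
For a block of cells with classes $(i,j)$ we may take $\alpha=s_i(z)$ and $\beta=|s_j(z)|$, for any $z\in I_k$. We quote the following results.

\begin{theorem}\label{thm:hom}
Fix $C_0$ and a compact set $\mathcal K\subset(0,\infty)^2$.
\begin{enumerate}[label={\rm(\roman*)}]
\item {\rm(\cite{LR}; \cite[Theorem 4.1]{BGZ})} If $M\ge1$ and $u'-u\in M\mathcal K$, then for $v\ge0$,
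\[
\Pp\bigl(G(u,u')\le\Lambda(u'-u)-vM^{1/3}\bigr)\le Ce^{-cv}.
\]
\item {\rm(\cite[Theorem 4.2]{BGZ})} If $U,U'\subset\Z^2$ have diameter at most $C_0N^{2/3}$ and $U'-U\subset N\mathcal K$, then for $v\ge0$,
\[
\Pp\Bigl(\max_{u\in U,\,u'\in U'}\{G(u,u')-\Lambda(u'-u)\}\ge vN^{1/3}\Bigr)\le Ce^{-cv}.
\]
\item {\rm(\cite{DV})} For $u=(p,q)$ put
\[
\pi_N(u)=\Bigl(\frac{\beta^2q-\alpha^2p}{2N^{2/3}},\ \frac{\alpha^3p+\beta^3q}{N}\Bigr).
\]
Copies of the weights, one for each $N$, can be coupled with a directed landscape so that almost surely
\[
N^{-1/3}\bigl(G(u,u')-(\alpha,\beta)\cdot(u'-u)\bigr)-\Ll\bigl(\pi_N(u);\pi_N(u')\bigr)\to0,
\]
uniformly for $(\pi_N(u);\pi_N(u'))$ in compact subsets of the domain of $\Ll$.
\end{enumerate}
\end{theorem}

In \cite{BGZ}, part (ii) is stated for the two ends of a parallelogram of length $r$ and width $2r^{2/3}$. A bounded number of these cover all our pairs $(u,u')$. In \cite{DV}, the time coordinate in (iii) is a multiple of $q/N$. After rescaling $\Ll$, it differs from ours by $O(N^{-1/3})$ on compact sets, which is immaterial because $\Ll$ is continuous.

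\subsection{Inhomogeneous weights}
Both remaining proofs use the Burke property \cite{BCS}. If $\iota,\jmath,\omega$ are independent exponential variables with rates $r_1,r_2,r_1+r_2$, then
\begin{equation}\label{burke}
\bigl(\omega+(\iota-\jmath)^+,\ \omega+(\jmath-\iota)^+,\ \iota\wedge\jmath\bigr)\ \text{ has the same law as }\ (\iota,\jmath,\omega).
\end{equation}
Lemma \ref{lem:inter} is known \cite{Weber,FS,BEMSS}. We include the queueing proof for completeness.

\begin{proof}[Proof of Lemma \ref{lem:inter}]
We treat two fast letters, with parameters $a$ and $a'$. The case of slow letters is symmetric. Since the letters are adjacent, their columns meet the same rows. Number these rows $1,2,\dots$ and call their parameters $b^{(l)}$. Let $\iota_l$ and $\omega_l$ be the weights in the first and second column. Each $G_\nu$ depends on these weights only through the array
\[
D(i,j)=\max_{i\le l\le j}\{\iota_i+\dots+\iota_l+\omega_l+\dots+\omega_j\},\qquad i\le j.
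\]
We show that the law of this array is symmetric in $a$ and $a'$. We may assume $a<a'$. Take an independent $\jmath_0\sim\Exp(a'-a)$ and define recursively
\[
\tilde\iota_l=\omega_l+(\iota_l-\jmath_{l-1})^+,\qquad\jmath_l=\omega_l+(\jmath_{l-1}-\iota_l)^+,\qquad\tilde\omega_l=\iota_l\wedge\jmath_{l-1}.
\]
By \eqref{burke} and induction, the variables $\tilde\omega_l\sim\Exp(a'-b^{(l)})$ and $\tilde\iota_l\sim\Exp(a-b^{(l)})$ are all independent. It suffices to check that the array $\tilde D$, with first column $\tilde\omega$ and second column $\tilde\iota$, equals $D$. This is a deterministic identity for arbitrary $\jmath_0\ge0$, so we may take $i=1$.

Put $\Omega_l=\omega_1+\dots+\omega_l$, $x_l=\iota_1+\dots+\iota_l-\Omega_{l-1}$ and $M_l=\max\{\jmath_0,x_1,\dots,x_l\}$. Induction gives $\jmath_l=M_l-x_l+\omega_l$, and hence $\tilde\iota_l=\omega_l+M_l-M_{l-1}$ and $\tilde\omega_l=\iota_l-M_l+M_{l-1}$. Therefore
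\[
D(1,j)=\Omega_j+\max_{l\le j}x_l,\qquad\tilde D(1,j)=\Omega_j+M_j+\max_{l\le j}\{x_l-M_l+\jmath_0-M_{l-1}\}.
\]
If $x_l\le\jmath_0$ for all $l\le j$, then all $M_l=\jmath_0$ and the two agree. Otherwise $M_j=\max_{l\le j}x_l$. The terms in the last maximum are then nonpositive, and the term of the first $l$ with $x_l>\jmath_0$ is zero. So the two agree in this case as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
For \eqref{up} we use the exponential moment method of \cite{Rains,EJS}. Let $\theta=c_0M^{-1/3}$, with $c_0$ so small that $z_\pm=z\pm\theta/2$ stay in a compact subset of $I_k$. Add a row below the rectangle, with an $\Exp(a_i-z_+)$ weight under each column of class $i$. Add a column on its left, with an $\Exp(z_+-b_j)$ weight next to each row of class $j$. The new corner has weight zero.

Let $S$ be the total weight of the new row, and let $S+S'$ be the passage time of the enlarged rectangle. By \eqref{burke} and induction over the cells, the increments of the passage time along the right side are independent, with law $\Exp(z_+-b_j)$ in a row of class $j$. Their sum is $S'$. Now $G[m]-S\le S'$, and $G[m]$ is independent of $S$. Hence
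\[
\log\E e^{\theta G[m]}\le\log\E e^{\theta S'}-\log\E e^{-\theta S}=\int_{z_-}^{z_+}m\cdot s(u)\,du\le\theta\,m\cdot s(z)+C\theta^3M .
\]
Markov's inequality gives \eqref{up}.

For \eqref{low}, sort the rows and columns by class. Give a column of class $i$ width $s_i(z)^2$ and a row of class $j$ height $s_j(z)^2$. The hypothesis says that the total width and height differ by at most $C_0$. The line of slope one from the lower left corner crosses fewer than $n$ homogeneous blocks. In a block with classes $(i,j)$ it spans $p$ whole columns and $q$ whole rows, where $p\,s_i(z)^2=q\,s_j(z)^2+O(1)$. By the formula for the shape function,
\[
\Lambda(p,q)=p\,s_i(z)+q\,|s_j(z)|+O(1).
\]
These rectangles are arranged in increasing order and use all but $O(1)$ rows and columns. So $G[m]$ is at least the sum of their passage times, while their values of $\Lambda$ add up to $m\cdot s(z)+O(1)$. Discard the empty ones, which costs $O(1)$. The others have bounded aspect ratios, and Theorem \ref{thm:hom}(i) applies to each.
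\end{proof}

\end{document}
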